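# A reflexive space with the hereditary scalar-plus-compact property, and a counterexample to Rosenthal's basis problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive Banach space $X$ with a basis such that every operator from a subspace of $X$ into $X$ is a scalar multiple of the inclusion plus a compact operator. This solves the reflexive scalar-plus-compact problem and the "multiple of the inclusion plus compact" problem. It also yields an infinite-dimensional Banach space whose space of bounded operators is reflexive. By the same method we construct a superreflexive space with a symmetric basis, not equivalent to the basis of any $\ell_p$, in which every normalized weakly null sequence has a subsequence equivalent to the basis. This answers Rosenthal's basis problem and Argyros's unique spreading model problem in the negative.

## 1. Introduction

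Scalars may be real or complex. Subspaces are closed, and operators are bounded and linear. We settle the problems studied in Sections 4 and 5 of the paper of Androulakis, Odell, Schlumprecht and Tomczak-Jaegermann [AOST].

### Few operators

Lindenstrauss [L] asked for an infinite-dimensional space on which every operator is a scalar plus a compact operator. Gowers and Maurey [GM1] constructed a reflexive space on which every operator is a scalar plus a strictly singular operator. Gowers [G] found a strictly singular non-compact operator on a subspace of their space, and Androulakis and Schlumprecht [AS1] found one on the whole space.

Argyros and Haydon [AH] solved Lindenstrauss's problem with an $\mathcal L_\infty$-space, which is necessarily non-reflexive. Two problems remained.

1. Is there a *reflexive* scalar-plus-compact space? This is raised in [AH].
2. Does every infinite-dimensional space $X$ have a subspace $Z$ and an operator $Z\to X$ that is not a multiple of the inclusion plus a compact operator? This is due to Gowers [G] and Schlumprecht [S2]. Sufficient conditions for a positive answer appear in [AOST, §5], [S2] and [ASa].

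To my knowledge, the closest earlier reflexive examples are those of Argyros and Motakis. In [AM1], the product of any three strictly singular operators on any subspace is compact. In [AM2], two factors suffice. These spaces do not have the scalar-plus-compact property.

**Theorem A.** *There is an infinite-dimensional reflexive Banach space $X$ with a Schauder basis such that, for every subspace $Z\subseteq X$, every operator $T:Z\to X$ has the form $\lambda\iota+K$, where $\lambda$ is a scalar, $\iota$ is the inclusion and $K$ is compact.*

This also answers the old question of whether $\mathcal L(Z)$ can be reflexive for an infinite-dimensional space $Z$.

**Corollary B.** *Every infinite-dimensional subspace of $X$ contains an infinite-dimensional subspace $Z$ such that $\mathcal L(Z)$ is a reflexive Banach space.*

### Unique spreading models

A normalized basis is a *Rosenthal basis* if every normalized block sequence has a subsequence equivalent to the basis. The following are Problems 3, 4 and 5 of [DLT].

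- (Rosenthal) Is every Rosenthal basis equivalent to the unit vector basis of $c_0$ or some $\ell_p$?
- (Argyros, see [AOST, Question 4.1]) If all spreading models of a reflexive space are equivalent, are they equivalent to one of these bases?
- ([DOS], see also the end of [AOST, §3]) If a reflexive space has only countably many spreading models, is one of them equivalent to one of these bases?

Positive answers were known under extra hypotheses. These include uniformity of the equivalence constants [FPR, AOST], the presence of $1$ in a Krivine set [AOST], and corresponding assumptions on dual spaces [FPR, DOS]. In general all three answers are negative.

**Theorem C.** *For each $1<p\le\infty$ there is a reflexive space $R_p$ with a normalized $1$-symmetric basis $(e_i)$ having the following properties.*

1. *Every seminormalized weakly null sequence has a subsequence that is equivalent to $(e_i)$ and spans a complemented subspace. Hence $(e_i)$ is a Rosenthal basis, and every spreading model of a normalized basic sequence in $R_p$ is equivalent to $(e_i)$.*
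2. *$\|e_1+\dots+e_n\|=n^{1/p}\omega(n)$, where $\omega(n)\to\infty$ and $\omega(n)=O(\log n)$. Hence $(e_i)$ is not equivalent to the unit vector basis of $c_0$ or of any $\ell_s$.*
3. *$R_p$ is superreflexive if $p<\infty$.*
4. *The compact operators form the only nonzero proper closed ideal of $\mathcal L(R_p)$.*

### The method

In spaces of Gowers–Maurey type, one can control an operator on sequences that stay bounded in the partition norms $\|\cdot\|_{(N)}$ defined below; see [GM2]. We call these sequences *flat*. The obstacle is that a non-compact operator can tend to zero on every flat sequence.

The new ingredient is an additional term in the implicit equation for the norm. It is an *infimal convolution* of partition norms, given in (2.2). It forces flat sequences to detect every seminormalized weakly null sequence of functionals (Lemma 3.1). Yet it is too small to disturb the usual estimates on rapidly increasing sequences (Lemma 4.1).

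The remaining ingredients of Theorem A are adapted from earlier work: implicit norms and rapidly increasing sequences [S1, GM1, AD], Maurey–Rosenthal coding [MR], and dependent sequences [GM1, AH]. Testing compactness on rapidly increasing sequences is also the strategy of [AH], where it rests on the $\mathcal L_\infty$ structure. All the estimates we need are proved here.

**Notation.** We write $\langle x,y\rangle=\sum_kx(k)y(k)$. For $E\subseteq\mathbb N$, $Ey$ is the restriction of $y$ to $E$. For $y,z\in c_{00}$, $y<z$ means $\max\operatorname{supp}y<\min\operatorname{supp}z$, and similarly for sets.

## 2. The space $X$

Put $m_1=2^{10}$ and $m_{j+1}=2^{m_j}$. If $L=m_j^2$ and $r=\log_2L$, then $r\ge20$, so $2+r(r+2)\le2^{r/2}=m_j$. Therefore
$$4L^{r+2}\le m_{j+1}.\tag{2.1}$$
In particular $m_j^2\le m_{j+1}$.

Let $\mathcal N$ be the set of norms $\nu$ on $c_{00}$ such that $\|\cdot\|_\infty\le\nu\le\|\cdot\|_{\ell_1}$ and $\nu(Ey)\le\nu(y)$ for all intervals $E$. For $\nu\in\mathcal N$ put
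$$\nu_{(N)}(y)=\sup\Big\{\sum_{i=1}^d\nu(E_iy):\ d\le N,\ E_1<\dots<E_d\text{ intervals}\Big\},\qquad A_h^\nu=\frac{\nu_{(m_{h+1})}}{m_h}.$$
The norms $\nu_{(N)}$ belong to $\mathcal N$ and increase with $N$, and $\nu_{(1)}=\nu$.

Let $\mathbf Q$ be the set of nonzero vectors in $c_{00}$ whose coordinates have rational real and imaginary parts. There are countably many tuples
$$s=(j;f_1,h_1,\dots,f_r,h_r),\qquad j\text{ odd},\quad r\ge0,\quad f_i\in\mathbf Q,\quad h_i\in\mathbb N.$$
Assign to each an infinite set $\Sigma(s)$ of even integers larger than $j+2$, in such a way that these sets are pairwise disjoint.

For odd $j$, call $(f_i,h_i)_{i=1}^d$ a *$j$-special sequence* for $\nu$ if

- $d\le m_{j+1}$, and $f_1<\dots<f_d$ belong to $\mathbf Q$;
- $h_i\in\Sigma(j;f_1,h_1,\dots,f_{i-1},h_{i-1})$ for each $i$;
- $|\langle f_i,y\rangle|\le A^\nu_{h_i}(y)$ for each $i$ and all $y\in c_{00}$.

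For even $j$ put $P_j^\nu=A_j^\nu$. For odd $j$ put
$$P_j^\nu(y)=\sup\frac1{m_j}\Big|\sum_{i=1}^d\langle f_i,Ey\rangle\Big|,$$
where the supremum is over all $j$-special sequences for $\nu$ and all intervals $E$. Finally, for $M,N\in\mathbb N$, put
$$K^\nu_{M,N}(y)=\inf\Big\{\frac12\nu_{(M)}(u)+\frac1M\nu_{(N)}(v)+\frac1N\|w\|_{\ell_1}:\ y=u+v+w,\ \ u,v,w\in c_{00}\Big\}.\tag{2.2}$$

Each $P_j^\nu$ and each $K_{M,N}^\nu$ is a seminorm, is at most $\|\cdot\|_{\ell_1}$, and does not increase under restriction to an interval. Each is nondecreasing as a function of $\nu$. Hence
$$\Gamma\nu=\max\Big\{\|\cdot\|_\infty,\ \sup_jP_j^\nu,\ \sup_{M,N}K_{M,N}^\nu\Big\}$$
defines an order-preserving map $\Gamma:\mathcal N\to\mathcal N$.

Let $\mu$ be the pointwise supremum of the nonempty set $\{\nu\in\mathcal N:\nu\le\Gamma\nu\}$. Then $\mu\in\mathcal N$ and $\mu\le\Gamma\mu$. It follows that $\Gamma\mu\le\Gamma\Gamma\mu$, and so $\Gamma\mu\le\mu$. Thus $\mu$ is a fixed point. Writing $\|\cdot\|=\mu$ and dropping superscripts, we have
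$$\|y\|=\max\Big\{\|y\|_\infty,\ \sup_jP_j(y),\ \sup_{M,N}K_{M,N}(y)\Big\}.\tag{2.3}$$

Let $Y$ be the completion of $(c_{00},\|\cdot\|)$. The unit vectors form a normalized bimonotone basis of $Y$. The space of Theorem A is
$$X=Y^*.$$

We record one simple fact. If $g_1<\dots<g_d$ are finitely supported elements of the unit ball of $X$ and $d\le m_{h+1}$, then
$$\Big|\Big\langle\frac1{m_h}\sum_{k=1}^dg_k,\ y\Big\rangle\Big|\le A_h(y)\qquad(y\in c_{00}).\tag{2.4}$$
Indeed, $|\langle g_k,y\rangle|\le\|E_ky\|$, where $E_k$ is the smallest interval containing $\operatorname{supp}g_k$. The members $f_i$ of a special sequence lie in the unit ball of $X$, because each $h_i$ is even. So (2.4) gives
$$P_j\le A_j\quad\text{for every }j.\tag{2.5}$$

## 3. Flat sequences detect all functionals

Call a sequence $(y_n)$ in $c_{00}$ *flat* if
$$\min\operatorname{supp}y_n\to\infty\qquad\text{and}\qquad\sup_n\|y_n\|_{(n)}<\infty,$$
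where $\min\emptyset=\infty$. Flat sequences form a vector space, and subsequences of flat sequences are flat.

**Lemma 3.1.** *Let $(x_n)$ be a weak\*-null sequence in $X$ with $\|x_n\|\ge\delta>0$. Then there are a subsequence $(x_{k_n})$ and a flat sequence $(y_n)$ such that $\inf_n|\langle x_{k_n},y_n\rangle|>0$.*

*Proof.* Put
$$|x|_N=\sup\{|\langle x,y\rangle|:\ y\in c_{00},\ \|y\|_{(N)}\le1\}.$$
These numbers are at most $\|x\|$ and are nonincreasing in $N$. After passing to a subsequence, $\alpha_N=\lim_n|x_n|_N$ exists for every $N$. Let $\alpha=\inf_N\alpha_N$.

Suppose $\alpha=0$. Choose $M$, then $N$, then $N'$ such that
$$\alpha_M<\frac\delta4,\qquad\alpha_N<\frac\delta{2M},\qquad\alpha_{N'}<\frac\delta{2N}.$$
Fix $n$ so large that $|x_n|_M$, $|x_n|_N$ and $|x_n|_{N'}$ satisfy the same three inequalities. Since $\|w\|_{(N')}\le\|w\|_{\ell_1}$, every decomposition $y=u+v+w$ gives
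$$|\langle x_n,y\rangle|\le\frac\delta2\Big(\frac12\|u\|_{(M)}+\frac1M\|v\|_{(N)}+\frac1N\|w\|_{\ell_1}\Big).$$
Hence $|\langle x_n,y\rangle|\le\frac\delta2K_{M,N}(y)\le\frac\delta2\|y\|$ for all $y\in c_{00}$. This contradicts $\|x_n\|\ge\delta$. So $\alpha>0$.

Choose $k_1<k_2<\cdots$ with $|x_{k_n}|_n>3\alpha/4$ and $\sum_{i\le n}|x_{k_n}(i)|<\alpha/4$. Choose $z_n\in c_{00}$ with $\|z_n\|_{(n)}\le1$ and $|\langle x_{k_n},z_n\rangle|>3\alpha/4$. Then $y_n=(n,\infty)z_n$ defines a flat sequence, and $|\langle x_{k_n},y_n\rangle|>\alpha/2$. ∎

## 4. Rapidly increasing sequences

A finite or infinite sequence $y_1<y_2<\cdots$ of nonzero vectors in $c_{00}$ is a *rapidly increasing sequence* (RIS) if there are positive integers $q_1<q_2<\cdots$ with
$$\|y_i\|_{(m_{q_i})}\le1\qquad\text{and}\qquad\sum_{l<i}\|y_l\|_{\ell_1}\le m_{q_i}.$$
A subsequence of a RIS is a RIS. A flat sequence of nonzero vectors, after multiplication by a suitable positive constant, has a subsequence that is a RIS. For a finite index set $I$ we write $y_I=\sum_{i\in I}y_i$.

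**Lemma 4.1.** *For every RIS, every finite $I$ and all $h,M,N$,*
$$K_{M,N}(y_I)\le2+\frac{|I|}M\qquad\text{and}\qquad P_h(y_I)\le2+\frac{|I|}{m_h}.$$

*Proof.* Given $N$, write $y_I=w+y_*+v$ as follows. The vector $v$ is the sum of the terms with $m_{q_i}\ge N$, the vector $y_*$ is the last of the remaining terms, and $w$ is the sum of the others. Missing parts are zero.

Then $\|v\|_{(N)}\le|I|$ and $\|y_*\|\le1$. If $w\ne0$ and $y_*=y_i$, then $\|w\|_{\ell_1}\le m_{q_i}<N$. By (2.2) and (2.3),
$$K_{M,N}(y_I)\le\|y_*\|+\frac1M\|v\|_{(N)}+\frac1N\|w\|_{\ell_1}\le2+\frac{|I|}M.$$

For the second estimate take $N=m_{h+1}$. Now $m_{q_i}<N$ implies $m_{q_i}\le m_h$, so $\|w\|_{\ell_1}\le m_h$. By (2.3) and (2.5),
$$P_h(y_I)\le A_h(w)+\|y_*\|+A_h(v)\le2+\frac{|I|}{m_h}.\qquad∎$$

**Lemma 4.2.** *Let $j\in\mathbb N$, $n=m_{j+1}$, $L=m_j^2$ and $\delta\ge1/L$. Let $(y_i)_{i=1}^n$ be a RIS such that $P_j(y_I)\le2+\delta|I|$ for every interval $I\subseteq[1,n]$. Then*
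$$\Big\|\sum_{i=1}^ny_i\Big\|_{(L)}\le2\delta n.$$
*By Lemma 4.1, the hypothesis on $P_j$ always holds with $\delta=1/m_j$.*

*Proof.* Consider the terms of (2.3). If $h<j$, then $P_h\le\frac12\|\cdot\|_{(L)}$ by (2.5). If $M\le L$, then $K_{M,N}\le\frac12\|\cdot\|_{(L)}$. By Lemma 4.1 and the hypothesis, every other term is at most $2+\delta|I|$ at $y_I$. Hence, for all intervals $I$,
$$\|y_I\|\le\max\Big\{2+\delta|I|,\ \frac12\|y_I\|_{(L)}\Big\}.\tag{4.1}$$

Put $\beta_r=\max\{\delta,2^{-r}\}$. We claim that for all $r\ge0$ and all intervals $I$,
$$\|y_I\|\le2L^r+\beta_r|I|\qquad\text{and}\qquad\|y_I\|_{(L)}\le4L^{r+1}+\beta_r|I|.\tag{4.2}$$
The first inequality is trivial for $r=0$. Suppose it holds for some $r$. Let $E_1<\dots<E_d$ be intervals with $d\le L$, and put $I_s=\{i\in I:\operatorname{supp}y_i\subseteq E_s\}$. The $I_s$ are disjoint intervals. The vector $E_sy_I$ is the sum of $y_{I_s}$ and at most two vectors $E_sy_i$, each of norm at most $1$. So
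$$\sum_s\|E_sy_I\|\le L(2L^r+2)+\beta_r|I|.$$
This gives the second inequality for $r$. That inequality and (4.1) give the first for $r+1$, which proves the claim.

Take $r=\log_2L$. Then $\beta_r=\delta$, and $4L^{r+1}\le n/L\le\delta n$ by (2.1). ∎

**Proposition 4.3.** *$Y$ is reflexive. Consequently $X$ is reflexive, and the coordinate functionals form a basis of $X$.*

*Proof.* For even $j$, a sum of $m_{j+1}$ successive vectors of norm at least $\varepsilon$ has norm at least $\varepsilon m_{j+1}/m_j$. So the basis of $Y$ is boundedly complete.

Suppose it is not shrinking. Then some $x\in X$ has tails $x_n=[n,\infty)x$ whose norms are bounded away from zero. These tails are weak\*-null. Take $(k_n)$ and $(y_n)$ from Lemma 3.1. The sequence $([k_n,\infty)y_n)_n$ is flat, and the values of $x$ on it are bounded away from zero.

After multiplying by scalars and passing to a subsequence, we obtain a RIS $(y'_i)$ with $\langle x,y'_i\rangle\ge\varepsilon>0$. Lemma 4.2 gives $\varepsilon\le2\|x\|/m_j$ for every $j$, which is impossible. James's criterion now shows that $Y$ is reflexive. ∎

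For even $h$, an *$h$-average* is a vector
$$u=\frac{m_h}{3m_{h+1}}\sum_{i=1}^{m_{h+1}}y_i,\qquad(y_i)\text{ a RIS}.$$
Every $h$-average satisfies
$$\|u\|_{(m_h)}\le1,\qquad A_{h'}(u)\le\frac1{m_{\min(h,h')}}\quad\text{for even }h'\ne h.\tag{4.3}$$
The first inequality follows from Lemma 4.2, and it implies the second when $h'<h$. When $h'>h$, Lemma 4.1 gives $A_{h'}(u)\le m_h/m_{h+1}\le1/m_h$.

**Lemma 4.4.** *Let $j$ be odd and $n=m_{j+1}$. Let $(f_i,h_i)_{i=1}^n$ be $j$-special, with $h_1<\dots<h_n$. Let $u_1<\dots<u_n$, where each $u_i$ is an $h_i$-average. Suppose that*
$$\sum_{l<i}\|u_l\|_{\ell_1}\le m_{h_i}\quad(i\le n)\qquad\text{and}\qquad\sum_{i=1}^n|\langle f_i,u_i\rangle|\le1.$$
*Then $\|\sum_{i=1}^nu_i\|\le2n/m_j^2$.*

*Proof.* By (4.3), $(u_i)$ is a RIS. Let $(f'_l,h'_l)_{l=1}^d$ be any $j$-special sequence and let $E$ be an interval. We show that
$$\sum_{l,i}|\langle f'_l,Eu_i\rangle|\le5.\tag{4.4}$$
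Every term is at most $1$.

There are at most $n^2$ terms with $h'_l\ne h_i$. By (4.3) each is at most $1/m_{j+2}\le1/n^2$. Together they contribute at most $1$.

Suppose $h'_l=h_i$. Since the sets $\Sigma(s)$ are disjoint, $l=i$ and $f'_k=f_k$ for all $k<i$. The term with the largest such $i$ contributes at most $1$. All other terms of this kind equal $|\langle f_i,Eu_i\rangle|$. With at most two exceptions $Eu_i\in\{0,u_i\}$, so they contribute at most $2+\sum_i|\langle f_i,u_i\rangle|\le3$. This proves (4.4).

Thus $P_j(u_I)\le5/m_j\le2$ for every $I$. Apply Lemma 4.2 with $\delta=1/m_j^2$. ∎

## 5. Proofs of Theorem A and Corollary B

Fix a subspace $Z\subseteq X$ and an operator $T:Z\to X$.

**Proposition 5.1.** *If $(x_k)$ is weakly null in $Z$, $(y_k)$ is flat, and $\langle x_k,y_k\rangle\to0$, then $\langle Tx_k,y_k\rangle\to0$.*

*Proof.* Suppose not. After passing to a subsequence and multiplying by scalars, we may assume that $\|x_k\|\le\frac12$, that $(y_k)$ is a RIS, and that $\langle Tx_k,y_k\rangle\ge\delta>0$.

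By a gliding hump argument, after passing to a further subsequence there are $g_1<g_2<\cdots$ in $\mathbf Q$ with $\sum_k\|x_k-g_k\|_X\le\frac12$. Then $\|g_k\|_X\le1$ and $\langle g_k,y_k\rangle\to0$. The sequences $(g_k)$ and $(Tx_k)$ are weakly null, and so is $(y_k)$ by Proposition 4.3. Passing to one more subsequence, we may therefore assume that
$$\sum_{k,l}|\langle g_k,y_l\rangle|\le1\qquad\text{and}\qquad\sum_{k\ne l}|\langle Tx_k,y_l\rangle|\le1.\tag{5.1}$$

Fix an odd $j$ and put $n=m_{j+1}$. We choose $h_i,F_i,f_i,u_i$ for $i=1,\dots,n$ by induction. Take $h_i\in\Sigma(j;f_1,h_1,\dots,f_{i-1},h_{i-1})$ larger than all earlier $h_l$, and so large that $\sum_{l<i}\|u_l\|_{\ell_1}\le m_{h_i}$. Take a set $F_i$ of $m_{h_i+1}$ integers lying after all earlier $F_l$. Put
$$f_i=\frac1{m_{h_i}}\sum_{k\in F_i}g_k,\qquad u_i=\frac{m_{h_i}}{3m_{h_i+1}}\sum_{k\in F_i}y_k.$$
By (2.4), $(f_i,h_i)_{i=1}^n$ is $j$-special. By (5.1), $\sum_i|\langle f_i,u_i\rangle|\le1$.

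Write
$$f=\frac1{m_j}\sum_if_i=\sum_ka_kg_k,\qquad u=\sum_iu_i=\sum_kb_ky_k.$$
Then $0\le a_k,b_k\le1$ and $\sum_ka_kb_k=n/(3m_j)$. We have $\|f\|_X\le1$ by (2.3), and $\|u\|\le2n/m_j^2$ by Lemma 4.4. The vector $x=\sum_ka_kx_k$ lies in $Z$, and $\|x\|\le2$. By (5.1),
$$\frac{\delta n}{3m_j}-1\le|\langle Tx,u\rangle|\le\frac{4\|T\|n}{m_j^2}.$$
Hence $\delta/3\le m_j/m_{j+1}+4\|T\|/m_j$. This fails for large odd $j$. ∎

**Proof of Theorem A.** Let $\mathcal W$ be the vector space of weakly null sequences in $Z$, and let $\mathcal F$ be the vector space of flat sequences. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Define linear maps $B_0,B_1$ from $\mathcal W$ to the algebraic dual of $\mathcal F$ by
$$(B_0\mathbf x)(\mathbf y)=\lim_{\mathcal U}\langle x_k,y_k\rangle,\qquad(B_1\mathbf x)(\mathbf y)=\lim_{\mathcal U}\langle Tx_k,y_k\rangle.$$
For given $\mathbf x$ and $\mathbf y$, both numbers are ordinary limits along a common subsequence. Proposition 5.1 therefore shows that $\ker(B_0\mathbf x)\subseteq\ker(B_1\mathbf x)$. So $B_1\mathbf x$ is a scalar multiple of $B_0\mathbf x$ for every $\mathbf x$.

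It follows that $B_0\mathbf x\mapsto B_1\mathbf x$ is a well-defined linear map on the range of $B_0$, and that every nonzero vector of that range is an eigenvector. Hence $B_1=\lambda B_0$ for a single scalar $\lambda$.

Put $S=T-\lambda\iota$, and suppose that $S$ is not compact. Since $Z$ is reflexive, there is $\mathbf x\in\mathcal W$ with $\inf_k\|Sx_k\|>0$. By Lemma 3.1, after replacing $\mathbf x$ by a subsequence, there is $\mathbf y\in\mathcal F$ with $\inf_k|\langle Sx_k,y_k\rangle|>0$. Then $(B_1\mathbf x-\lambda B_0\mathbf x)(\mathbf y)\ne0$, a contradiction. ∎

For Corollary B we use a theorem of Szankowski [Sz], combined with Maurey–Pisier [MP]; see also [LT2, §1.g] and [DLT, §6].

> A Banach space that fails to have cotype $2+\varepsilon$ for some $\varepsilon>0$ has a subspace without the compact approximation property (CAP).

The rest of the deduction is a standard argument about spaces of compact operators; compare [K] and [GS].

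**Proof of Corollary B.** Every infinite-dimensional subspace of $X$ contains a normalized sequence $(z_k)$ with $\sum_k\|z_k-g_k\|\le1$ for some normalized block sequence $(g_k)$. By (2.4),
$$\Big\|\sum_{k\le m_{j+1}}\pm z_k\Big\|\le m_j+1$$
for all even $j$ and all signs. So the subspace has no finite cotype. It therefore contains a subspace $Z$ without the CAP, and $Z$ is necessarily infinite-dimensional.

Let $(K_n)$ be a bounded sequence in the space $\mathcal K(Z)$ of compact operators. Since $Z$ is separable and reflexive, a subsequence converges in the weak operator topology. By Theorem A, its limit is $\lambda I+K$ with $K\in\mathcal K(Z)$.

If $\lambda\ne0$, then $I$ lies in the weak operator closure of a ball of $\mathcal K(Z)$. By convexity it lies in the strong operator closure of that ball. A bounded net that converges strongly converges uniformly on compact sets, so $Z$ would have the CAP. Hence $\lambda=0$.

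Give the unit balls $B_Z$ and $B_{Z^*}$ their weak topologies. The map sending $A$ to the function $(z,z^*)\mapsto z^*(Az)$ embeds $\mathcal K(Z)$ isometrically in $C(B_Z\times B_{Z^*})$. By dominated convergence, our subsequence converges weakly to $K$. By the Eberlein–Šmulian theorem, $\mathcal K(Z)$ is reflexive. It has codimension one in $\mathcal L(Z)$, so $\mathcal L(Z)$ is reflexive. ∎

## 6. Proof of Theorem C

This section is independent of Sections 2–5. We again use infimal convolutions to obtain a detection lemma. We now also need flat sequences to have infinite subsequences dominated by the basis, a phenomenon known from Schlumprecht's space [AS2]. To achieve both, we use convolutions of every finite length, with weights that allow the last term to be dropped at a small cost.

### 6.1. An auxiliary norm

A *lattice norm* on $c_{00}$ is a norm $\nu$ with $\nu(y)\le\nu(z)$ whenever $|y|\le|z|$. For such a norm put
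$$\nu_{[N]}(y)=\max\Big\{\sum_{i=1}^N\nu(E_iy):\ E_1,\dots,E_N\text{ pairwise disjoint sets}\Big\}.$$
This is a lattice norm. It satisfies $\nu\le\nu_{[N]}\le N\nu$ and $(\nu_{[M]})_{[N]}\le\nu_{[MN]}$. Moreover,
$$\sum_{i=1}^N\nu(z_i)\le\nu_{[N]}(y)\qquad\text{whenever }z_i\ge0\text{ and }\sum_iz_i\le|y|.\tag{6.1}$$
To see this, assign each $k\in\operatorname{supp}y$ at random to at most one set $E_i$, choosing $E_i$ with probability $z_i(k)/|y(k)|$. Then $z_i$ is the expectation of $E_i|y|$, and (6.1) follows by convexity.

Put $N_1=2$ and $N_{t+1}=2N_t^2$. These are powers of $2$, and $2N_sN_t\le N_{\max(s,t)+1}$.

A *scheme* is a tuple of integers $\sigma=(t_0,\dots,t_r)$ with $r\ge0$ and $1\le t_0\le\dots\le t_r$. Its *weights* are
$$w_0=\frac14\min\Big\{1,\Big(\frac{t_0+r}{t_0^2}\Big)^{1/4}\Big\},\qquad w_j=\frac{32^{-r}}{t_{j-1}}\quad(1\le j\le r).$$
For a lattice norm $\nu$ define
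$$\nu_\sigma(y)=\inf\Big\{\sum_{j=0}^rw_j\,\nu_{[N_{t_j}]}(y^j):\ y=\sum_{j=0}^ry^j\Big\}.$$
Here $j$ is an index, not an exponent. Put $r'=\max\{r-1,0\}$, and define $\nu_\sigma^-$ by the same formula with the same weights, but with both sums restricted to $0\le j\le r'$.

Both are lattice norms, and $\nu_\sigma\le\nu_\sigma^-$. When $y\ge0$, the infima may be restricted to nonnegative $y^j$: replace $y^j$ coordinatewise by $y|y^j|/\sum_l|y^l|$. If $\nu\le\|\cdot\|_{\ell_1}$, then putting all of $y$ into the last term gives
$$\nu_\sigma(y)\le t_{r'}^{-1/4}\|y\|_{\ell_1}.\tag{6.2}$$

Let $\nu^0=\|\cdot\|_\infty$ and $\nu^{d+1}=\max\{\|\cdot\|_\infty,\sup_\sigma\nu^d_\sigma\}$. These norms increase to a permutation-invariant lattice norm $\rho\le\|\cdot\|_{\ell_1}$. The convergence is uniform on the unit sphere of each finite-dimensional coordinate subspace. Hence $\nu^d_\sigma\to\rho_\sigma$, and
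$$\rho=\max\Big\{\|\cdot\|_\infty,\ \sup_\sigma\rho_\sigma\Big\}.\tag{6.3}$$
The scheme $(t)$ gives
$$\rho_{[N_t]}\le4t^{1/4}\rho.\tag{6.4}$$

**Lemma 6.1.** *Let $\phi(n)=\rho(e_1+\dots+e_n)$. Then $n/\phi(n)\to\infty$ and $n/\phi(n)=O(\log n)$.*

*Proof.* If $n\le N_t$, then (6.4) gives $n\le4t^{1/4}\phi(n)$. Since $N_t\ge2^t$, this proves the second assertion.

Let $c=\limsup\phi(n)/n\le1$. For each $\varepsilon>0$ there is $C_\varepsilon$ with $\phi(k)\le(c+\varepsilon)k+C_\varepsilon$ for all $k$. Hence $\limsup_n\rho_{[N]}(e_1+\dots+e_n)/n\le c$ for each fixed $N$.

Fix $t$. If $t_0\le t$, then $\rho_\sigma\le\frac14\rho_{[N_t]}$. Otherwise $\rho_\sigma\le t^{-1/4}\|\cdot\|_{\ell_1}$ by (6.2). So (6.3) gives $c\le\max\{c/4,t^{-1/4}\}$. As $t$ is arbitrary, $c=0$. ∎

**Lemma 6.2.** *If the sets $F_i$ are pairwise disjoint, then $\rho\big(\sum_i\rho(F_iy)e_i\big)\le\rho(y)$ for all $y\in c_{00}$.*

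*Proof.* Write $Qy=\sum_i\rho(F_iy)e_i$. We show by induction on $d$ that $\nu^d(Qy)\le\rho(y)$ for all $y$. The case $d=0$ is clear.

Assume the inequality for $d$. Since $E(Qy)=Q\big((\bigcup_{i\in E}F_i)y\big)$, we get $\nu^d_{[N]}(Qy)\le\rho_{[N]}(y)$ for all $N$. If $y=\sum_jy^j$, then $0\le Qy\le\sum_jQy^j$. Hence $\nu^d_\sigma(Qy)\le\rho_\sigma(y)\le\rho(y)$ for every scheme $\sigma$, which gives the inequality for $d+1$. ∎

### 6.2. The domination estimate

Define
$$\Psi=\sum_{s=1}^\infty\frac{\rho_{[N_s]}}{s(s+1)},\qquad\Phi=\Psi_{[2]}.$$
Since $\sum_ss^{1/4}/(s(s+1))\le\frac12+\frac43<2$, inequality (6.4) gives $\rho\le\Psi\le8\rho$. Hence $\Phi\le16\rho$.

**Lemma 6.3.** *$\Phi_\sigma^-\le\Psi$ for every scheme $\sigma$.*

*Proof.* Put $t=t_0$ and $\kappa=(t+\frac12)/(t+1)$. Let $\sigma'=(t_0+1,\dots,t_{r'}+1)$, and let $w'_j$ be its weights. Since $t+1+r'\ge t+r$,
$$w_0\le\Big(1+\frac1t\Big)^{1/2}w_0'\le\Big(1+\frac1{2t}\Big)w'_0.$$
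Also $w'_j\ge16w_j$ for $1\le j\le r'$. Therefore
$$\frac t{t+1}w_0\le\kappa w_0',\qquad8w_j\le\kappa w'_j\quad(1\le j\le r').\tag{6.5}$$

Let $\Theta=\sum_{s>t}\rho_{[N_s]}/(s(s+1))$, so that $\Theta\ge\rho/(t+1)$. We have $\frac1{s(s+1)}\le\frac2{(s+1)(s+2)}$ for $s\ge2$. Hence
$$\Phi_{[N_t]}\le\sum_{s\ge1}\frac{\rho_{[2N_sN_t]}}{s(s+1)}\le\frac t{t+1}\rho_{[N_{t+1}]}+2\Theta.$$
For $j\ge1$ we use the cruder bound $\Phi_{[N_{t_j}]}\le8\rho_{[2N_{t_j}]}\le8\rho_{[N_{t_j+1}]}$.

Let $b=\sum_{j=0}^{r'}b^j$ with all $b^j\ge0$. By (6.5) and $w_0\le\frac14$,
$$\sum_{j=0}^{r'}w_j\Phi_{[N_{t_j}]}(b^j)\le\kappa\sum_{j=0}^{r'}w'_j\,\rho_{[N_{t_j+1}]}(b^j)+\frac12\Theta(b).$$
Take the infimum over such decompositions and use $\rho_{\sigma'}\le\rho$. This gives
$$\Phi_\sigma^-(b)\le\kappa\rho(b)+\frac12\Theta(b)\le\frac t{t+1}\rho(b)+\Theta(b)\le\Psi(b).\qquad∎$$

**Proposition 6.4.** *Let $F_1,F_2,\dots$ be pairwise disjoint nonempty finite sets, and put $s_i=(|F_1|+\dots+|F_i|)^4$. Let $k_1,k_2,\dots$ be powers of $2$ with $k_{i+1}\ge N_{s_i}k_i$. If $\operatorname{supp}y_i\subseteq F_i$ and $\rho_{[k_i]}(y_i)\le1$ for all $i$, then*
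$$\rho\Big(\sum_ia_iy_i\Big)\le32\,\rho(a)\qquad(a\in c_{00}).$$

*Proof.* We prove the following statement by induction on $d$.

> $(*_d)$ Let $D\ge1$ be a power of $2$. Let $I$ be a finite set with $k_i\ge D$ for all $i\in I$. Let $z_i$ be supported in $F_i$, and put $b=\sum_{i\in I}\rho_{[k_i/D]}(z_i)e_i$. Then $\nu^d(\sum_{i\in I}z_i)\le2\Phi(b)$.

The proposition follows by taking $D=1$ and $z_i=a_iy_i$, and letting $d\to\infty$.

Since $\|z_i\|_\infty\le b_i$, statement $(*_0)$ holds. Assume $(*_d)$.

We first note a consequence. In the setting of $(*_d)$, if $N$ is a power of $2$ and $k_i\ge DN$ for all $i\in I$, then
$$\nu^d_{[N]}\Big(\sum_{i\in I}z_i\Big)\le2\Phi_{[N]}(b).\tag{6.6}$$
Indeed, let $E_1,\dots,E_N$ be disjoint, and put $c^l=\sum_{i\in I}\rho_{[k_i/(DN)]}(E_lz_i)e_i$. Then $\sum_lc^l\le b$. Applying $(*_d)$ with $DN$ in place of $D$ gives $\nu^d(E_l\sum_iz_i)\le2\Phi(c^l)$. Summing over $l$ and using (6.1) proves (6.6).

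Now take $D,I,z_i,b$ as in $(*_{d+1})$. We may assume that all $z_i\ne0$. It suffices to show that $\nu^d_\sigma(\sum_{i\in I}z_i)\le2\Phi(b)$ for each scheme $\sigma$. Put
$$\tau=t_{r'},\qquad H=\{i\in I:k_i\ge DN_\tau\},\qquad J=I\setminus H.$$

*The indices in $H$.* Given a nonnegative decomposition $Hb=\sum_{j=0}^{r'}b^j$, put $z^j=\sum_{i\in H}(b^j_i/b_i)z_i$. Then $\sum_jz^j=\sum_{i\in H}z_i$. Since $t_j\le\tau$ for $j\le r'$, inequality (6.6) gives $\nu^d_{[N_{t_j}]}(z^j)\le2\Phi_{[N_{t_j}]}(b^j)$. Taking the infimum and using Lemma 6.3, we obtain
$$\nu^d_\sigma\Big(\sum_{i\in H}z_i\Big)\le2\Phi^-_\sigma(Hb)\le2\Psi(Hb).$$

*The indices in $J$.* Suppose $J\ne\emptyset$, and let $l=\max J$. Then $\nu^d_\sigma(z_l)\le\rho(z_l)\le b_l$.

If $J$ has another element, then $D\le k_{l-1}$. So
$$N_\tau>\frac{k_l}D\ge\frac{k_l}{k_{l-1}}\ge N_{s_{l-1}},$$
and thus $\tau>s_{l-1}$. By (6.2),
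$$\nu^d_\sigma\Big(\sum_{i\in J\setminus\{l\}}z_i\Big)\le\tau^{-1/4}\Big(\sum_{i<l}|F_i|\Big)\|Jb\|_\infty\le\|Jb\|_\infty.$$
In every case $\nu^d_\sigma(\sum_{i\in J}z_i)\le2\|Jb\|_\infty\le2\Psi(Jb)$.

Adding the two estimates gives
$$\nu^d_\sigma\Big(\sum_{i\in I}z_i\Big)\le2\Psi(Hb)+2\Psi(Jb)\le2\Phi(b).\qquad∎$$

### 6.3. The spaces $R_p$

Let $1<p\le\infty$ and $1/p+1/q=1$. Let
$$\eta(y)=\rho(|y|^q)^{1/q}$$
be the $q$-convexification of $\rho$, which is again a lattice norm. Define $R_p$ as the completion of $c_{00}$ under the dual norm
$$\|x\|=\sup\{|\langle x,y\rangle|:\ y\in c_{00},\ \eta(y)\le1\}.$$
The unit vectors form a normalized $1$-symmetric basis. Averaging over permutations gives
$$\|e_1+\dots+e_n\|=\frac n{\phi(n)^{1/q}}=n^{1/p}\Big(\frac n{\phi(n)}\Big)^{1/q}.$$
So Lemma 6.1 proves part 2 of Theorem C.

Let $(x_i)$ be a normalized sequence of disjointly supported vectors in $c_{00}$, and put $F_i=\operatorname{supp}x_i$. Lemma 6.2, applied to $|y|^q$, gives $\eta(\sum_i\eta(F_iy)e_i)\le\eta(y)$. Hence
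$$\Big|\Big\langle\sum_ia_ix_i,y\Big\rangle\Big|\le\sum_i|a_i|\,\eta(F_iy)\le\|a\|\,\eta(y).$$
Therefore
$$\Big\|\sum_ia_ix_i\Big\|\le\|a\|.\tag{6.7}$$

**Proposition 6.5.** *Every normalized block sequence $(x_i)$ in $R_p$ has a subsequence that is equivalent to $(e_i)$ and spans a complemented subspace.*

*Proof.* Put
$$|x|_t=\sup\{|\langle x,y\rangle|:\ y\in c_{00},\ \rho_{[N_t]}(|y|^q)\le1\}.$$
These lattice norms are at most $\|x\|$ and are nonincreasing in $t$. Pass to a subsequence along which $\alpha_t=\lim_i|x_i|_t$ exists for every $t$. We claim that $\alpha=\inf_t\alpha_t$ is positive.

Suppose $\alpha=0$. Choose $t_0$ with $\alpha_{t_0}<1/16$ and put $r=t_0^2$, so that $w_0=1/4$. Each further weight $w_j$ depends only on $r$ and $t_{j-1}$. So we can choose $t_1,\dots,t_r$ successively to form a scheme $\sigma$ with
$$\alpha_{t_j}<2^{-j-2}w_j\qquad(0\le j\le r).$$
Fix $i$ with $|x_i|_{t_j}<2^{-j-2}w_j$ for all $j\le r$.

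If $\eta(y)<1$, then $\rho_\sigma(|y|^q)<1$. So $|y|^q=\sum_jz^j$ with $z^j\ge0$ and $\rho_{[N_{t_j}]}(z^j)\le1/w_j$. Since $|y|\le\sum_j(z^j)^{1/q}$ and $w_j\le1$,
$$|\langle x_i,y\rangle|\le\sum_{j=0}^r|x_i|_{t_j}\,w_j^{-1/q}\le\sum_{j=0}^r2^{-j-2}\le\frac12.$$
This contradicts $\|x_i\|=1$, and the claim follows.

We can now choose inductively a power of two $k_i$, then a term of the sequence (relabelled $x_i$), and then a vector $y_i$ supported in $F_i=\operatorname{supp}x_i$. We do this so that the growth condition of Proposition 6.4 holds and
$$\rho_{[k_i]}(|y_i|^q)\le1,\qquad\langle x_i,y_i\rangle=\alpha/2.$$
Proposition 6.4, applied to the vectors $|y_i|^q$, gives $\eta(\sum_ib_iy_i)\le32\,\eta(b)$. By duality,
$$Vx=\frac2\alpha\sum_i\langle x,y_i\rangle e_i$$
defines a bounded operator on $R_p$. By (6.7), so does $Ua=\sum_ia_ix_i$. Since $VU=I$, the sequence $(x_i)$ is equivalent to $(e_i)$, and $UV$ is a projection onto its closed span. ∎

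**End of the proof of Theorem C.** By Proposition 6.5 and part 2, no normalized block sequence is equivalent to the unit vector basis of $c_0$ or $\ell_1$. By James's theorem on unconditional bases [LT1, §1.c], $R_p$ is reflexive.

Part 1 follows from Proposition 6.5 by the Bessaga–Pełczyński selection principle and the principle of small perturbations [LT1, §1.a]. For the statement on spreading models, recall that normalized basic sequences in a reflexive space are weakly null.

For part 3, let $p<\infty$. The norm $\eta$ satisfies an upper $q$-estimate on disjoint vectors, so $R_p$ satisfies a lower $p$-estimate. Fix $1<s<p$. If $\|a\|_{\ell_s}\le1$, the $k$th largest coordinate of $|a|$ is at most $k^{-1/s}$. Part 2 then gives
$$\|a\|\le\sum_{i\ge0}2^{-i/s}\,2^{i/p}\,\omega(2^i)<\infty.$$
Together with (6.7), this shows that $R_p$ satisfies an upper $s$-estimate. A Banach lattice with an upper $s$-estimate for some $s>1$ and a lower $p$-estimate for some $p<\infty$ has an equivalent uniformly convex norm [LT2, §1.f].

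For part 4, let $T\in\mathcal L(R_p)$ be non-compact. There is a normalized weakly null sequence $(x_i)$ with $\inf_i\|Tx_i\|>0$. By part 1 we may assume that $(x_i)$ and $(Tx_i)$ are both equivalent to $(e_i)$, and that $(Tx_i)$ spans a complemented subspace. Then the identity factors through $T$. So every proper ideal consists of compact operators. Every nonzero closed ideal contains the closure of the finite-rank operators, which is $\mathcal K(R_p)$ because $R_p$ has a basis. ∎

**Remarks.** The constant $\alpha$ in Proposition 6.5 depends on the sequence. This is unavoidable, by the positive results under uniformity in [FPR] and [AOST, Proposition 4.2]. The space $X$ of Theorem A has no finite cotype, and our arguments do not decide whether a superreflexive scalar-plus-compact space exists.

## References

[AOST] G. Androulakis, E. Odell, Th. Schlumprecht, N. Tomczak-Jaegermann, *On the structure of the spreading models of a Banach space*, Canad. J. Math. 57 (2005); arXiv:math/0305082. Numbering refers to the arXiv version.

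[ASa] G. Androulakis, F. Sanacory, *On the "multiple of the inclusion plus compact" problem*, arXiv:math/0701354.

[AS1] G. Androulakis, Th. Schlumprecht, *Strictly singular, non-compact operators exist on the space of Gowers and Maurey*, J. London Math. Soc. 64 (2001).

[AS2] G. Androulakis, Th. Schlumprecht, *The Banach space S is complementably minimal and subsequentially prime*, Studia Math. 156 (2003).

[AD] S. A. Argyros, I. Deliyanni, *Examples of asymptotic $\ell_1$ Banach spaces*, Trans. Amer. Math. Soc. 349 (1997).

[AH] S. A. Argyros, R. G. Haydon, *A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem*, Acta Math. 206 (2011).

[AM1] S. A. Argyros, P. Motakis, *A reflexive hereditarily indecomposable space with the hereditary invariant subspace property*, Proc. London Math. Soc. 108 (2014).

[AM2] S. A. Argyros, P. Motakis, *A dual method of constructing hereditarily indecomposable Banach spaces*, Positivity 20 (2016).

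[DOS] S. J. Dilworth, E. Odell, B. Sari, *Lattice structures and spreading models*, Israel J. Math. 161 (2007).

[DLT] P. Dodos, J. Lopez-Abad, S. Todorcevic, *Banach spaces and Ramsey theory: some open problems*, arXiv:1006.2668.

[FPR] V. Ferenczi, A. M. Pelczar, C. Rosendal, *On a question of Haskell P. Rosenthal concerning a characterization of $c_0$ and $\ell_p$*, Bull. London Math. Soc. 36 (2004).

[GS] G. Godefroy, P. D. Saphar, *Duality in spaces of operators and smooth norms on Banach spaces*, Illinois J. Math. 32 (1988).

[G] W. T. Gowers, *A remark about the scalar-plus-compact problem*, in Convex Geometric Analysis, MSRI Publ. 34 (1998).

[GM1] W. T. Gowers, B. Maurey, *The unconditional basic sequence problem*, J. Amer. Math. Soc. 6 (1993).

[GM2] W. T. Gowers, B. Maurey, *Banach spaces with small spaces of operators*, Math. Ann. 307 (1997).

[K] N. J. Kalton, *Spaces of compact operators*, Math. Ann. 208 (1974).

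[L] J. Lindenstrauss, *Some open problems in Banach space theory*, Séminaire Choquet 15 (1975–76), exp. 18.

[LT1], [LT2] J. Lindenstrauss, L. Tzafriri, *Classical Banach Spaces I* and *II*, Springer, 1977 and 1979.

[MP] B. Maurey, G. Pisier, *Séries de variables aléatoires vectorielles indépendantes et propriétés géométriques des espaces de Banach*, Studia Math. 58 (1976).

[MR] B. Maurey, H. P. Rosenthal, *Normalized weakly null sequence with no unconditional subsequence*, Studia Math. 61 (1977).

[S1] Th. Schlumprecht, *An arbitrarily distortable Banach space*, Israel J. Math. 76 (1991).

[S2] Th. Schlumprecht, *How many operators exist on a Banach space?*, Contemp. Math. 321 (2003).

[Sz] A. Szankowski, *Subspaces without the approximation property*, Israel J. Math. 30 (1978).
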